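\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,times,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ncal}{\mathcal N}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Convex bodies with few concurrent normals]{Convex bodies in $\R^n$ with only $O(\sqrt n)$ concurrent normals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\R^n$ be a convex body. According to the concurrent normals conjecture, some point lies on $2n$ normals of $\partial K$. We prove that no lower bound linear in $n$ holds. In every dimension there are smooth, positively curved bodies, arbitrarily close to the ball, for which no point lies on more than $C\sqrt n$ normals, where $C$ is an absolute constant. The proof removes spheres of critical points by pushing them out through a boundary, a device reminiscent of work of Giamb\`o, Giannoni and Piccione on orthogonal geodesic chords.
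\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper uses outward pushing deformations to construct convex hypersurfaces that are met orthogonally by very few of the lines through any given point. We begin with the problem and with what is known about it.

\subsection{Normals to a convex hypersurface}
A \emph{normal} of a convex body $K\subset\R^n$ is a line through a point of $\partial K$, its \emph{foot}, which is orthogonal to a supporting hyperplane at that point. Normals are counted by their feet.

\begin{defin}
We denote by $\Ncal(n)$ the largest integer $N$ such that every convex body in $\R^n$ has an interior point lying on at least $N$ normals.
\end{defin}

An ellipsoid with distinct semi-axes shows that $\Ncal(n)\le2n$. If $K$ is smooth and centrally symmetric, Ljusternik--Schnirelman theory on the projective space gives $2n$ normals through the center. The \emph{concurrent normals conjecture} \cite[Problem~A3]{CFG} states that $\Ncal(n)=2n$.

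The planar case is elementary. Heil \cite{Heil1,Heil2} settled the case $n=3$, and found a point on six normals in all higher dimensions. Pardon \cite{Pardon} proved the conjecture for $n=4$ when the boundary is of class $C^{1,1}$. The location of the points with six normals is studied in \cite{MM,GP}, and a symplectic interpretation of the problem is given in \cite{DE}. For polytopes more is true: there is always a point on $2n+2$ normals \cite{NPS}, and on $2n+4$ normals if $n\ge3$ and the polytope is simple and generic \cite{NP}. The general case is still listed as open in \cite{Siersma}, and we know of no published upper bound for $\Ncal(n)$ below $2n$.

Our main result is that $\Ncal(n)$ is of smaller order than the conjecture predicts.

\begin{teo}\label{thm:main}
There is a constant $C$ with the following property. For every $n\ge2$ there is a convex body $K\subset\R^n$, with $C^\infty$ boundary of positive curvature, such that no point of $\R^n$ lies on more than $C\sqrt n$ normals of $K$. The body can be chosen arbitrarily $C^\infty$-close to the unit ball.
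\end{teo}

Thus $\Ncal(n)=O(\sqrt n)$. The conjecture fails for all large $n$, and so does every lower bound $cn^\alpha$ with $c>0$ and $\alpha>\frac12$. We do not compute $C$, and we do not know whether the exponent $\frac12$ is optimal.

\subsection{Reduction to functions on the sphere}
For $v\in\Sph^{n-1}$ and $\ell\in\R^n$, write $\ell^\top=\ell-\langle\ell,v\rangle v$. The gradient on the sphere is denoted by $\nabla^S$ and the Euclidean one by $\nabla$.

\begin{rem}\label{rem:support}
Let $h\in C^\infty(\Sph^{n-1})$. For small $c>0$, the function $1+ch$ is the support function of a convex body with smooth, positively curved boundary. This boundary is parameterized by its outer unit normal, through $v\mapsto(1+ch(v))v+c\nabla^Sh(v)$. The point $c\ell$ lies on the normal of direction $v$ if and only if
\begin{equation}\label{eq:crit}
\nabla^Sh(v)=\ell^\top,
\end{equation}
that is, if and only if $v$ is a critical point of $h-\langle\ell,\cdot\rangle$. It is therefore enough to find $h$ such that \eqref{eq:crit} has at most $C\sqrt n$ solutions for every $\ell$.
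\end{rem}

\subsection{On outward pushing deformations}
Two features of the paper \cite{GGP} on orthogonal geodesic chords in concave disks have analogues in our construction. The first is that the topological invariant used there equals $2$ in every dimension, once a chord is no longer identified with its reverse. Without a symmetry, a sphere of critical points is worth only two points. The second is that the deformations of \cite{GGP} push curves outwards through the boundary, and may be stopped by curves that are critical only for one-sided variations. Such curves are not solutions of the problem, and the method of \cite{GGP} is designed to avoid them.

Here a similar phenomenon is put to use. Our spheres of critical points correspond to interior critical points of a function on a region with boundary, and they collapse at the boundary. We push an interior critical point out of the region. A whole sphere then disappears, and only isolated critical points on the boundary remain. No theorem of \cite{GGP} is needed.

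Trading interior critical points for boundary ones is a known operation in Morse theory; see \cite{BNR}, and \cite{BL,Bar} for functions without interior critical points. Our task is to carry it out while controlling all the functions $h-\langle\ell,\cdot\rangle$ at once, and in a form that can be iterated.

\section{Main ideas of the proof}\label{sec:ideas}

Consider a quadratic form with four eigenvalues of high multiplicity, and call its eigenspaces \emph{blocks}. For $\ell=0$ each block contains a sphere of critical points. Breaking the symmetry of a block of dimension $a$ produces a copy of our problem on $\Sph^{a-1}$, and the four contributions add up. The proof consists of the following steps.

\begin{itemize}
\item We deform the quadratic form so that, for every $\ell$, at most \emph{two} blocks carry a sphere of critical points (Section~\ref{sec:push}). The deformation involves a number of additional coordinates that does not depend on the size of the blocks.
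\item We arrange that each block carries at most one sphere, and that the remaining critical points have bounded total multiplicity (Section~\ref{sec:class}).
\item In each block we insert a function constructed in lower dimension. As $\ell$ varies, the critical spheres shrink to points, where a generic smooth perturbation would look quadratic and give too many critical points. We therefore multiply the inserted function by a factor which is flat at the origin of the block (Section~\ref{sec:count}).
\end{itemize}

The dimension is then multiplied by four, while the number of critical points is only doubled, up to an additive constant. Iteration gives the exponent $\frac12$ (Section~\ref{sec:proof}).

\section{The functional framework}\label{sec:frame}

\subsection{Stable functions}
Convergence in $C^\infty$ means uniform convergence of all derivatives on compact sets. The induction requires a bound that survives a particular type of perturbation.

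\begin{defin}\label{def:stable}
A function $h\in C^\infty(\Sph^{n-1})$ is \emph{$N$-stable} if, whenever $\ell_k\to\ell$ in $\R^n$ and $\theta_k\to0$ in $C^\infty(\R^2)$, the equation
\begin{equation}\label{eq:pert}
\nabla^Sh(v)=e^{\tau}\ell_k^\top,\qquad\tau=\theta_k\big(h(v),\langle\ell_k,v\rangle\big),
\end{equation}
has at most $N$ solutions for all large $k$. The least $N$ for which there is an $N$-stable function on $\Sph^{n-1}$ is denoted by $\nu(n)$.
\end{defin}

Constant sequences with $\theta_k=0$ show that \eqref{eq:crit} then has at most $N$ solutions for every $\ell$. In particular $N\ge2$.

If $h$ is defined on a neighborhood of the sphere, \eqref{eq:crit} is equivalent to the \emph{Lagrange system}
\begin{equation}\label{eq:lagr}
\nabla h(v)-2\lambda v=\ell,\qquad|v|^2=1,
\end{equation}
in which $\lambda$ is determined by $v$. For \eqref{eq:pert} one replaces $\ell$ by $e^\tau\ell_k$.

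\begin{rem}\label{rem:large}
If $h$ ranges over a bounded subset of $C^2$, there is $R$ such that for $|\ell|\ge R$ the system \eqref{eq:lagr} has exactly two solutions, both nondegenerate. Indeed, $\langle\ell,\cdot\rangle/|\ell|$ is a Morse function with two critical points.
\end{rem}

Consider a real analytic system with as many equations as unknowns. A solution which is isolated among the complex solutions has a finite \emph{multiplicity}, the dimension of its local algebra. After a small analytic deformation, the multiplicities of the nearby complex solutions add up to this number \cite[\S5]{AGV}. We call this \emph{conservation of number}. In complex equations, $|w|^2$ stands for the sum of the squares of the components of $w$. The following standard fact is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:semi}
Let $x$ be a zero of multiplicity $m<\infty$ of a real analytic map $f$ between spaces of equal dimension, and let $f_k\to f$ in $C^\infty$ near $x$. Then $x$ has a neighborhood in which $f_k$ has at most $m$ zeros for all large $k$.
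\end{lem}

\begin{lem}\label{lem:base}
For every $n\ge1$ we have $\nu(n)\le2n$.
\end{lem}
\begin{proof}
Take $h(v)=\sum_jjv_j^2$, so that \eqref{eq:lagr} reads $2(j-\lambda)v_j=\ell_j$, $|v|^2=1$. If $\lambda\in\{1,\dots,n\}$, then $v$ is determined up to the sign of one component. Otherwise $\lambda$ determines $v$, and it is a root of the polynomial of degree $2n$ obtained by clearing denominators in $\sum_j\ell_j^2/(4(j-\lambda)^2)=1$. So there are finitely many complex solutions. If no $\ell_j$ vanishes, only the second case occurs and the total multiplicity is at most $2n$. By conservation of number this holds for every $\ell$, and Lemma~\ref{lem:semi} applies.
\end{proof}

\subsection{Blocks and resonant solutions}
We write $v=(x,w_1,w_2,w_3,w_4)$, where $x\in\R^4$ and the \emph{blocks} $w_i$ belong to Euclidean spaces. We shall consider functions
\[
H(v)=G(x)+\sum_{i=1}^4\varphi_i(x)|w_i|^2+\text{terms linear in the $w_i$},
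\]
with $\varphi_1<\varphi_2<\varphi_3<\varphi_4$ on the closed unit ball of $\R^4$.

\begin{defin}
A solution $(v,\lambda)$ of the Lagrange system of $H$ is \emph{$i$-resonant} if $\lambda=\varphi_i(x)$. It is \emph{regular} if it is not $i$-resonant for any $i$. The $i$-th block is \emph{active} at $\ell$ if there is an $i$-resonant solution with parameter $\ell$.
\end{defin}

\section{Pushing a critical point through the boundary}\label{sec:push}

The basic deformation takes place on the strip $[-1,1]\times\R$, with coordinates $(p,Q)$. For a function $f$ on the strip, set
\[
W(f)=\big\{\partial_pf(p,Q):\ |p|\le1,\ \partial_Qf(p,Q)=0\big\}.
\]

\begin{lem}\label{lem:sep}
There are smooth functions $E$ and $F$ on the strip, bounded together with their first derivatives, such that $E=0$ for $|p|\le\frac9{10}$, $\inf F>0$, and the functions
\[
f_1=Q^2+E,\qquad f_2=Q^2+E+(1-p^2)F
\]
satisfy $W(f_1)\cap W(f_2)=\emptyset$.
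\end{lem}
\begin{proof}
Let $\psi(p)=p+\frac14(1-p^2)$. It increases from $-1$ to $1$ on $[-1,1]$, and
\[
\psi'=1-\tfrac p2,\qquad 1-\psi^2=(1-p^2)\big(1-\tfrac p2-\tfrac1{16}(1-p^2)\big).
\]
The last factor is positive on $[-1,1]$. Fix a smooth function $\rho_0$ supported in $[-1,1]$, with $\rho_0'(0)=3$ and $\rho_0'\ge-1$. Put $\rho(t)=\sigma\rho_0(t/\sigma)$, where $\sigma>0$ is small. Fix also a smooth function $\zeta:[-1,1]\to[0,1]$ which vanishes for $|p|\le\frac9{10}$ and equals $1$ near $\pm1$. With $t=Q-\psi(p)$, define
\[
E=\zeta(p)\rho(t),\qquad F=\frac{1-\psi(p)^2+(1-\zeta(p))\rho(t)}{1-p^2}.
\]
Since $\rho=O(\sigma)$, we have $\inf F>0$ for small $\sigma$. Moreover
\[
f_2=Q^2+1-\psi(p)^2+\rho(t).
\]
Without the last term, $f_2$ would have a saddle at $Q=\psi=0$. That term pushes the saddle along its level line $t=0$ and out of the strip, as we now check.

Let $\eta\in W(f_2)$. At the corresponding point $2Q+\rho'(t)=0$, so
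\[
\eta=-\psi'(2\psi+\rho')=2\psi't.
\]
If $\eta=0$, then $t=0$ and $\psi=Q=-\frac32$, which is impossible. If $|t|<\sigma$, then $|\eta|\le3\sigma$. If $|t|\ge\sigma$, then $Q=0$ and $\eta=-2\psi\psi'$. This is negative only when $\psi>0$, in which case $p>-\frac14$ and $\psi'<\frac98$. Hence
\[
W(f_2)\subset\left[-\tfrac94,+\infty\right[\,\setminus\{0\}.
\]

Let now $\eta\in W(f_1)$. Then $2Q+\zeta\rho'(t)=0$ and $\eta=2Q\psi'+\zeta'\rho(t)$. If $|t|\ge\sigma$ or $|p|\le\frac9{10}$, then $\eta=0$. Otherwise $Q=\psi+O(\sigma)$ and $|p|>\frac9{10}$. Since $Q=-\frac12\zeta\rho'\le\frac12$, we must have $p<-\frac9{10}$. There $\psi<-0.85$ and $\psi'>1.45$, so
\[
\eta=2\psi\psi'+O(\sigma)<-\tfrac94
\]
for small $\sigma$. The two sets are therefore disjoint.
\end{proof}

We use two copies of this deformation. Write $x=(p,q,p',q')$, and take $w_i\in\R^5$. For $\gamma>0$, set $Q=q/\sqrt\gamma$, $Q'=q'/\sqrt\gamma$ and
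\[
\Lambda=E(p,Q)+F(p,Q)|w_2|^2,\qquad\Lambda'=E(p',Q')+F(p',Q')|w_3|^2.
\]
Define
\[
H_\gamma=\tfrac12\big(p'^2+q^2+|w_3|^2+|w_4|^2\big)-\tfrac12\big(p^2+q'^2+|w_1|^2+|w_2|^2\big)+\gamma\Lambda-\gamma\Lambda'.
\]
The coefficients of the blocks are
\[
\varphi_1=-\tfrac12,\quad\varphi_2=-\tfrac12+\gamma F(p,Q),\quad\varphi_3=\tfrac12-\gamma F(p',Q'),\quad\varphi_4=\tfrac12,
\]
and they are strictly ordered for small $\gamma$.

\begin{prop}\label{prop:two}
If $\gamma$ is small enough, at most two blocks of $H_\gamma$ are active at any $\ell$.
\end{prop}
\begin{proof}
Exchanging $(p,q)$ with $(p',q')$ and $w_i$ with $w_{5-i}$ changes the sign of $H_\gamma$. We may thus assume, by contradiction, that along a sequence $\gamma\to0$ there are parameters $\ell$ at which blocks $1$ and $2$ are active, together with one of blocks $3$ and $4$. The Lagrange equations are
\begin{align}
-(1+2\lambda)p+\gamma\,\partial_p\Lambda&=\ell_p,&(1-2\lambda)q+\sqrt\gamma\,\partial_Q\Lambda&=\ell_q,\label{eq:pq}\\
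(1-2\lambda)p'-\gamma\,\partial_{p'}\Lambda'&=\ell_{p'},&-(1+2\lambda)q'-\sqrt\gamma\,\partial_{Q'}\Lambda'&=\ell_{q'},\label{eq:pq2}
\end{align}
and $2(\varphi_i-\lambda)w_i=\ell_i$ for $i=1,\dots,4$. We call the $1$- and $2$-resonant solutions \emph{lower}, and the third one \emph{upper}. They have $\lambda=-\frac12+O(\gamma)$ and $\lambda=\frac12+O(\gamma)$ respectively.

The lower solutions give $\ell_1=0$, $\ell_2=0$ and $\ell_p=O(\gamma)$. The upper one shows that $\ell_3$, $\ell_4$ and $\ell_{p'}$ are $O(\gamma)$.

At the upper solution we then have $w_2=0$ and $p=O(\gamma)$. Hence $\partial_Q\Lambda=0$ there, and \eqref{eq:pq} gives $\ell_q=O(\gamma)$.

At both lower solutions, $p'$, $w_3$ and $w_4$ are $O(\gamma)$, so that $\partial_{Q'}\Lambda'=O(\gamma^2)$. Dividing the second equation of \eqref{eq:pq} by $\sqrt\gamma$, we see that $Q$ is bounded and
\begin{equation}\label{eq:Q}
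2Q+\partial_Q\Lambda=O(\sqrt\gamma).
\end{equation}
Pass to a subsequence along which $\ell_p/\gamma$ converges to some $\eta$, and the coordinates $(p,Q)$ of both lower solutions converge.

At the $1$-resonant solution, $1+2\lambda=0$ and $w_2=0$. By \eqref{eq:pq} and \eqref{eq:Q}, its limit satisfies $\partial_pf_1=\eta$ and $\partial_Qf_1=0$. Moreover, \eqref{eq:pq2} gives $\ell_{q'}=O(\gamma^{5/2})$.

At the $2$-resonant solution, $1+2\lambda=2\gamma F(p,Q)$ and $w_1=0$. By \eqref{eq:pq2} and the estimate just obtained, $q'\to0$. Also $q=\sqrt\gamma\,Q\to0$, and therefore $|w_2|^2=1-p^2+o(1)$. By \eqref{eq:pq} and \eqref{eq:Q}, the limit satisfies
\[
-2pF+\partial_pE+(1-p^2)\partial_pF=\eta,\qquad2Q+\partial_QE+(1-p^2)\partial_QF=0.
\]
These equations say that $\partial_pf_2=\eta$ and $\partial_Qf_2=0$. Thus $\eta\in W(f_1)\cap W(f_2)$, contradicting Lemma~\ref{lem:sep}.
\end{proof}

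From now on $\gamma$ is fixed as in Proposition~\ref{prop:two}.

\section{Classification of the critical points}\label{sec:class}

Given integers $a_1,\dots,a_4\ge1$, we take $w_i=(z_i,u_i)\in\R^4\times\R^{a_i}$, so that
\[
n=20+a_1+a_2+a_3+a_4.
\]
Let $G_0$ and $\varphi_i$ now be \emph{polynomials} that approximate the corresponding coefficients of $H_\gamma$ in the $C^1$ norm on the unit ball of $\R^4$. For a small $\varepsilon>0$, set
\begin{equation}\label{eq:H}
H(v)=G(x)+\sum_{i=1}^4\big(\varphi_i(x)|w_i|^2+\varepsilon\langle x,z_i\rangle\big),\qquad G(x)=G_0(x)+\varepsilon\sum_{j=1}^4e^{x_j}.
\end{equation}
The terms $\langle x,z_i\rangle$ will make each critical sphere unique. The exponentials will rule out curves of critical points.

Write $\ell=(\xi,\ell_1,\dots,\ell_4)$, with $\ell_i=(\eta_i,b_i)\in\R^4\times\R^{a_i}$. The Lagrange system of $H$ is
\begin{align}
\nabla G(x)+\sum_i\big(|w_i|^2\nabla\varphi_i(x)+\varepsilon z_i\big)-2\lambda x&=\xi,\label{eq:x}\\
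\varepsilon x+2(\varphi_i(x)-\lambda)z_i&=\eta_i,\label{eq:z}\\
2(\varphi_i(x)-\lambda)u_i&=b_i,\label{eq:u}\\
|x|^2+\sum_i|w_i|^2&=1.\label{eq:s}
\end{align}
When all the $a_i$ equal $1$, we call it the \emph{reduced system}.

\begin{rem}\label{rem:reduced}
Given $\ell$, choose orthonormal coordinates in $\R^{a_i}$ so that $b_i$ lies on the first axis. By \eqref{eq:u}, the regular solutions are exactly those of the reduced system. They have the same multiplicities, because the additional equations have the invertible factors $\varphi_i-\lambda$. The $i$-resonant solutions are obtained from those of the reduced system by rotating $u_i$.
\end{rem}

\begin{lem}\label{lem:two}
The data $G_0$, $\varphi_i$ and $\varepsilon$ can be chosen, independently of the $a_i$, so that at most two blocks of $H$ are active at any $\ell$.
\end{lem}
\begin{proof}
By Remark~\ref{rem:reduced} it suffices to consider the reduced system. Suppose that three blocks are active for a sequence of data with $\varepsilon\to0$ and with coefficients converging in $C^1$ to those of $H_\gamma$. The resonant solutions are bounded, and hence so are the parameters $\ell$. A limit along a subsequence contradicts Proposition~\ref{prop:two}.
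\end{proof}

These data are fixed for the rest of the paper. The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:finite}
Every real solution of the reduced system is isolated among its complex solutions. There is an integer $M$ such that, for every real $\ell$, the multiplicities of the real solutions add up to at most $M$.
\end{lem}

To describe the $i$-resonant solutions we introduce
\[
\mu=\lambda-\varphi_i(x),\qquad y=|u_i|^2,\qquad X=\big(x,z_i,y,(w_j)_{j\ne i}\big).
\]
Apart from the $i$-th equation \eqref{eq:u}, the Lagrange system involves only $X$ and $\mu$. We refer to these remaining equations as the \emph{external} ones.

\begin{lem}\label{lem:res}
Assume that the $i$-th block is active at $\ell$.
\begin{enumerate}
\item We have $b_i=0$, and $X$ takes the same value $X_*$ at all $i$-resonant solutions.
\item At $(X,\mu)=(X_*,0)$, the Jacobian of the external equations with respect to $X$ is invertible. They therefore define $y=Y(\mu)$ as an analytic function near $\mu=0$.
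\item The order of vanishing $d_i\ge0$ of $Y$ at $0$ is finite, and $d_i+2$ is the total multiplicity of the $i$-resonant solutions of the reduced system.
\end{enumerate}
\end{lem}
\begin{proof}
For $\mu=0$, equation \eqref{eq:u} gives $b_i=0$, and \eqref{eq:z} gives $x=\eta_i/\varepsilon$. This determines $\lambda$, and then each $w_j$ with $j\ne i$. Next, \eqref{eq:s} determines $|w_i|^2=|z_i|^2+y$, and \eqref{eq:x} determines $z_i$. This proves (1).

For (2), apply the same sequence of eliminations to the linearized equations. The variations of $x$, $w_j$, $|w_i|^2$, $z_i$ and $y$ vanish in turn.

The function $Y$ is the same for the reduced system, which near its $i$-resonant solutions is equivalent to $\mu u_i=0$, $u_i^2=Y(\mu)$. If $Y(0)>0$, there are two simple solutions. If $Y(0)=0$, then $Y\not\equiv0$ by Lemma~\ref{lem:finite}, and the origin is a solution of multiplicity $d_i+2$.
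\end{proof}

\section{Counting lemmas}\label{sec:count}

Let $g$ be an $N$-stable function on $\Sph^{a-1}$. Set $\chi(y)=e^{-1/y}$ for $y>0$, and define
\begin{equation}\label{eq:P}
P(u)=\chi(|u|^2)\,g(u/|u|),\qquad P(0)=0.
\end{equation}
This function is smooth on $\R^a$ and \emph{flat}: on bounded sets, each of its derivatives is $O(|u|^s)$ for every $s$.

Throughout this section we are given:
\begin{itemize}
\item sequences $\delta_k\to0$ of positive numbers and $b_k\to0$ in $\R^a$;
\item a smooth function $Y(\mu)$ with finite order of vanishing $d\ge0$ at $\mu=0$;
\item functions $Y_k$ and $T_k$ of $(\mu,\alpha,\beta)$, defined on a fixed cube around the origin of $\R^3$, with $Y_k\to Y(\mu)$ and $T_k\to0$ in $C^\infty$.
\end{itemize}
We fix $\mu_0>0$ so small that $Y^{(d)}\ne0$ and $2\mu_0|Y^{(d+1)}|\le|Y^{(d)}|$ on $[-\mu_0,\mu_0]$, this interval being interior to the domain. We study the system
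\begin{equation}\label{eq:loc}
\delta_k\nabla P(u)-2\mu u=e^{T_k}b_k,\qquad|u|^2=Y_k,
\end{equation}
where $Y_k$ and $T_k$ are evaluated at $\big(\mu,\delta_kP(u),\langle b_k,u\rangle\big)$, and where $|u|\le1$ and $|\mu|\le\mu_0$.

\begin{prop}\label{prop:loc}
For all large $k$, the system \eqref{eq:loc} has at most $N+2d+2$ solutions.
\end{prop}

A solution with $y=|u|^2>0$ is called \emph{inner} if $|\mu|\le\sqrt{\delta_k}\,y^3$, and \emph{outer} otherwise. The proposition rests on the following two lemmas.

\begin{lem}\label{lem:inner}
For large $k$ there are at most $N$ inner solutions.
\end{lem}

\begin{lem}\label{lem:outer}
For large $k$ there are at most $2d+2$ outer solutions, and there are none if $b_k=0$.
\end{lem}

In the proofs we write $\delta$ and $b$ for $\delta_k$ and $b_k$. The constants in the estimates are independent of $k$ and of the solution.

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
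Assume that, along a subsequence, there are more than $N$ inner solutions. Write $u=\sqrt y\,\omega$ with $\omega\in\Sph^{a-1}$. The radial and tangential parts of the first equation of \eqref{eq:loc} are
\begin{equation}\label{eq:radtan}
2\sqrt y\,\big(\delta\chi'(y)g(\omega)-\mu\big)=e^{T_k}\langle b,\omega\rangle,\qquad\delta\chi(y)\nabla^Sg(\omega)=e^{T_k}\sqrt y\,b^\top.
\end{equation}
By flatness, an inner solution satisfies $|b|=O(\sqrt\delta\,y^{7/2})$, and all three arguments of $Y_k$ are $O(\sqrt\delta\,y^3)$. With $y_0=Y_k(0,0,0)$, we get $y=y_0+O(\sqrt\delta\,y^3)$. Hence $y_0>0$ and $y/y_0\to1$. Put
\[
s=\sqrt\delta\,y_0^3,\qquad\mu=s\tilde\mu,\qquad y=y_0+s\tilde y,\qquad b=s\sqrt{y_0}\,\tilde b.
\]
Then $\tilde\mu$, $\tilde y$ and $\tilde b$ are bounded.

Set $A=g(\omega)$ and $B=\langle\tilde b,\omega\rangle$. The radial equation and the second equation of \eqref{eq:loc} become
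\begin{align*}
\tilde\mu&=s^{-1}\delta\chi'(y)A-\tfrac12e^{T_k}\sqrt{y_0/y}\,B,\\
\tilde y&=s^{-1}\Big[Y_k\big(s\tilde\mu,\ \delta\chi(y)A,\ s\sqrt{y_0y}\,B\big)-Y_k(0,0,0)\Big],
\end{align*}
where $T_k$ has the same arguments as $Y_k$. Regard the right-hand sides as functions of four independent variables $(\tilde\mu,\tilde y,A,B)$. Every derivative of $\chi$ is $O(y^3)$, and $s/y_0\to0$. So these functions converge in $C^\infty$ to $-B/2$ and $Y'(0)\tilde\mu$ respectively. The limit equations are linear and uniquely solvable for $(\tilde\mu,\tilde y)$. Consequently, for large $k$, the equations determine $(\tilde\mu,\tilde y)$, in any given large ball, as functions of $(A,B)$ on a fixed box, and these functions are bounded in $C^\infty$. In particular, an inner solution is determined by $\omega$.

The tangential equation now reads
\begin{equation}\label{eq:child}
\nabla^Sg(\omega)=e^{\vartheta_k(A,B)}\,(\ell_k')^\top,\qquad\ell_k'=\frac{\sqrt{y_0}\,b}{\delta\chi(y_0)}=\kappa_k\tilde b,
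\end{equation}
where
\[
\vartheta_k=T_k+\frac12\log\frac y{y_0}+\frac1y-\frac1{y_0},\qquad\kappa_k=\frac{y_0^4\,e^{1/y_0}}{\sqrt\delta}.
\]
Since $1/y-1/y_0=-\sqrt\delta\,y_0^2\,\tilde y/y$, we have $\vartheta_k\to0$ in $C^\infty$. Also $\kappa_k\to\infty$. Using a fixed cutoff, we may assume that $\vartheta_k$ is defined on all of $\R^2$ and tends to $0$ in $C^\infty(\R^2)$.

Suppose that a subsequence of $\ell_k'$ converges. Then \eqref{eq:child} has the form \eqref{eq:pert}, with $\theta_k(A,B')=\vartheta_k(A,B'/\kappa_k)$. It has at most $N$ solutions for large $k$, since $g$ is $N$-stable.

Otherwise $|\ell_k'|\to\infty$, and we may assume that $\ell_k'/|\ell_k'|$ converges to a unit vector $\hat\ell$. Divided by $e^{\vartheta_k}|\ell_k'|$, equation \eqref{eq:child} converges in $C^1$ to $\hat\ell^\top=0$. So it has exactly two solutions for large $k$. Since $N\ge2$, both cases give a contradiction.
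\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
At an outer solution, flatness gives $\delta|\nabla P(u)|=O(\sqrt\delta\,|\mu|\,|u|)$. Hence $2|\mu|\,|u|=(1+o(1))|b|$, and in particular $b\ne0$. Set
\[
m=m(\mu)=\frac{|b|}{2|\mu|},\qquad\hat b=\frac b{|b|},\qquad u=m\tilde u.
\]
Then $|\tilde u|=1+o(1)$, and for large $k$ the number $\mu$ belongs to one of the two intervals
\[
J^\pm=\big\{\mu:\ 0<\pm\mu\le\mu_0,\ \ m(\mu)\le2,\ \ \sqrt\delta\,m(\mu)^6\le2|\mu|\big\}.
\]
For $\mu\in J^\pm$, the first equation of \eqref{eq:loc} becomes
\begin{equation}\label{eq:fix}
\tilde u=\mp e^{T_k}\hat b+\frac{\delta\,\nabla P(m\tilde u)}{2\mu m},
\end{equation}
with $T_k$ evaluated at $\big(\mu,\ \delta P(m\tilde u),\ 2|\mu|m^2\langle\hat b,\tilde u\rangle\big)$.

We differentiate with respect to $\log|\mu|$ and $\tilde u$, on the set $J^\pm\times\{|\tilde u|\le2\}$. By flatness, $\nabla P(m\tilde u)/m$ and all its derivatives are $O(m^6)$. So the last term of \eqref{eq:fix} is $O(\sqrt\delta)$, with all its derivatives. The arguments of $T_k$ have bounded derivatives, so $T_k$ too tends to $0$ with all its derivatives. By the contraction principle, \eqref{eq:fix} has a unique solution $\tilde u(\mu)$ in the ball $|\tilde u|\le2$. Moreover $\tilde u(\mu)\pm\hat b$ tends to $0$ uniformly on $J^\pm$, with all its derivatives in $\log|\mu|$.

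Write $Y_k=Y_k^0(\mu)+\alpha U_k+\beta V_k$, where $Y_k^0(\mu)=Y_k(\mu,0,0)$. Then $U_k,V_k\to0$ in $C^\infty$. The second equation of \eqref{eq:loc} takes the form $S_k(\mu)=Y_k^0(\mu)$, with
\[
S_k=m^2|\tilde u|^2-\delta P(m\tilde u)\,U_k-2|\mu|m^2\langle\hat b,\tilde u\rangle V_k.
\]
The quotient $S_k/m^2$ tends to $1$ uniformly on $J^\pm$, and its derivatives in $\log|\mu|$ tend to $0$. Therefore, for each fixed $j$,
\[
S_k^{(j)}(\mu)=(1+o(1))\,\frac{(-1)^j(j+1)!\,|b|^2}{4\mu^{j+2}}.
\]
For large $k$ it follows that, on $J^\pm$,
\[
\left|\frac{S_k^{(d+1)}}{S_k^{(d)}}\right|=\frac{d+2+o(1)}{|\mu|}>\frac1{\mu_0}\ge\left|\frac{(Y_k^0)^{(d+1)}}{(Y_k^0)^{(d)}}\right|.
\]
So $S_k^{(d)}/(Y_k^0)^{(d)}$ is strictly monotone, and it takes the value $1$ at most once. By Rolle's theorem, $S_k-Y_k^0$ has at most $d+1$ zeros in each of $J^+$ and $J^-$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
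If $b_k\ne0$, there is no solution with $u=0$, and the two lemmas give the bound. If $b_k=0$, there is no outer solution. The solutions with $u=0$ are then zeros of $Y_k^0$, and there are at most $d$ of them because $(Y_k^0)^{(d)}\ne0$.
\end{proof}

\section{Proof of the main Theorem~\ref{thm:main}}\label{sec:proof}

Let $H$ be the function \eqref{eq:H}, and let $M$ be the constant of Lemma~\ref{lem:finite}.

\begin{prop}\label{prop:step}
For $i=1,\dots,4$, let $g_i$ be an $N$-stable function on $\Sph^{a_i-1}$, and let $P_i$ be the associated function \eqref{eq:P}. For all sufficiently small $\delta>0$, the restriction to $\Sph^{n-1}$ of
\[
h_\delta(v)=H(v)+\delta\sum_{i=1}^4P_i(u_i)
\]
is $(2N+2M)$-stable.
\end{prop}
\begin{proof}
Assume that the conclusion fails for a sequence $\delta_k\to0$. For each $k$ there are then sequences of parameters and of functions violating Definition~\ref{def:stable}. By Remark~\ref{rem:large} and the implicit function theorem, the limits of these parameters lie in a ball independent of $k$. A diagonal choice gives $\ell_k\to\ell$ and $\theta_k\to0$ such that
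\begin{equation}\label{eq:sysk}
\nabla h_{\delta_k}(v)-2\lambda v=e^\tau\ell_k,\qquad|v|^2=1,\qquad\tau=\theta_k\big(h_{\delta_k}(v),\langle\ell_k,v\rangle\big)
\end{equation}
has more than $2N+2M$ solutions for every $k$.

The systems \eqref{eq:sysk} converge in $C^\infty$ to the Lagrange system of $H$ with parameter $\ell$, and their solutions are bounded. For large $k$, these solutions therefore lie in any prescribed neighborhood of the solution set of the limit system. By Remark~\ref{rem:reduced} and Lemma~\ref{lem:finite}, this set consists of finitely many regular solutions, of total multiplicity $m_0$, and of the resonant solutions of the active blocks. By Lemma~\ref{lem:semi}, at most $m_0$ solutions of \eqref{eq:sysk} lie near the regular ones.

Let the $i$-th block be active. Denote by $b_k$ the component of $\ell_k$ along $u_i$, so that $b_k\to0$ by Lemma~\ref{lem:res}. Apart from the equation for $u_i$, the system \eqref{eq:sysk} depends on $u_i$ only through
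\[
y=|u_i|^2,\qquad\alpha=\delta_kP_i(u_i),\qquad\beta=\langle b_k,u_i\rangle.
\]
Substitute $\lambda=\varphi_i(x)+\mu$, and regard $(\mu,\alpha,\beta)$ as independent parameters. These equations then converge in $C^\infty$ to the external equations of Lemma~\ref{lem:res}, which do not involve $\alpha$ and $\beta$. By part (2) of that lemma, for large $k$ they determine $X$ near $X_*$ as a smooth function of $(\mu,\alpha,\beta)$ on a fixed cube. In particular
\[
y=Y_k(\mu,\alpha,\beta),\qquad\tau=T_k(\mu,\alpha,\beta),
\]
with $Y_k\to Y$ and $T_k\to0$ in $C^\infty$. Together with the equation for $u_i$, this is exactly the system \eqref{eq:loc}, and $(u_i,\mu)$ determines $(v,\lambda)$. By Proposition~\ref{prop:loc}, at most $N+2d_i+2$ solutions lie near the $i$-resonant ones.

By Lemma~\ref{lem:two} at most two blocks are active. By Lemmas~\ref{lem:finite} and~\ref{lem:res}, we have $m_0+\sum(d_i+2)\le M$, the sum being over the active blocks. So for large $k$ the number of solutions of \eqref{eq:sysk} is at most
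\[
m_0+\sum(N+2d_i+2)\le2N+2M,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $C=46+2M$. We show by induction that
\[
\nu(n)+2M\le C\sqrt n\qquad\text{for all }n\ge1.
\]
For $n\le23$ this follows from Lemma~\ref{lem:base}. For $n\ge24$, write $n-20=a_1+a_2+a_3+a_4$ with the $a_i$ as nearly equal as possible, so that $1\le a_i\le n/4$. Proposition~\ref{prop:step} gives
\[
\nu(n)+2M\le2\max_i\big(\nu(a_i)+2M\big)\le2C\sqrt{n/4}=C\sqrt n.
\]
Hence there is $h\in C^\infty(\Sph^{n-1})$ for which \eqref{eq:crit} has at most $C\sqrt n$ solutions for every $\ell\in\R^n$. By Remark~\ref{rem:support}, the body with support function $1+ch$ has the required properties for all small $c>0$.
\end{proof}

\begin{rem}
The number of blocks enters the argument only through Proposition~\ref{prop:two}. A function with $r$ blocks, of which at most two are active at any $\ell$, would give the exponent $1/\log_2r$. We have not found one with $r\ge5$. We also do not know whether $\Ncal(n)$ tends to infinity.
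\end{rem}

\appendix
\section{Two facts on multiplicities}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:semi}]
If the statement fails, then along a subsequence $f_k$ has $m+1$ distinct zeros converging to $x$. We use Kergin interpolation \cite{Kergin,MiMi}. To $m+1$ points of a ball it associates a linear operator from $C^m$ functions to polynomials of degree at most $m$, which preserves the values at those points. It depends continuously on the points and on the function, and it gives the Taylor polynomial when the points coincide.

The polynomials of degree at most $m$ that vanish at our $m+1$ zeros form a subspace $Z_k$ of codimension $m+1$. We may assume that $Z_k$ converges to a subspace $Z$ of the same codimension. For every smooth $\phi$ and every component $f_k^j$ of $f_k$, the interpolant of $\phi f_k^j$ belongs to $Z_k$. In the limit, the Taylor polynomial of $\phi f^j$ at $x$ belongs to $Z$. Hence the local algebra of $f$ at $x$ has dimension at least $m+1$, a contradiction.
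\end{proof}

For Lemma~\ref{lem:finite} we need the following theorem of Ax \cite{Ax}.

\begin{teo}\label{thm:ax}
Let $y_1,\dots,y_r$ be power series in one variable over $\C$, without constant term and linearly independent over $\mathbb Q$, where $r\ge1$. Then the field $\C(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})$ has transcendence degree at least $r+1$ over $\C$.
\end{teo}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Suppose that a real solution is not isolated. Then there is a nonconstant holomorphic arc of complex solutions through it, along which the $\varphi_i(x)$ are distinct. If no $\lambda-\varphi_i(x)$ vanishes identically on the arc, then \eqref{eq:z}--\eqref{eq:s} give
\begin{equation}\label{eq:secular}
w_i=\frac{(\eta_i-\varepsilon x,\ b_i)}{2(\varphi_i(x)-\lambda)},\qquad1-|x|^2=\sum_i\frac{|\eta_i-\varepsilon x|^2+b_i^2}{4(\varphi_i(x)-\lambda)^2}.
\end{equation}
We distinguish three cases.

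\emph{Both $x$ and $\lambda$ are constant.} If the solution is regular, \eqref{eq:secular} determines it. If it is $i$-resonant, the elimination in the proof of Lemma~\ref{lem:res}(1) determines it up to the sign of $u_i$. In either case the arc is constant, which is excluded.

\emph{The point $x$ is constant, hence real, and $\lambda$ is not constant.} The second equation of \eqref{eq:secular} is then an identity in $\lambda$. So $|x|=1$ and all the numerators vanish. As they are sums of real squares, $w_i=0$ for all $i$. Then \eqref{eq:x} determines $\lambda$, a contradiction.

\emph{The point $x$ is not constant.} By \eqref{eq:z}, no $\lambda-\varphi_i(x)$ vanishes identically, so \eqref{eq:secular} holds. The $w_i$ thus belong to the field $\mathbb K=\C(x_1,\dots,x_4,\lambda)$ of meromorphic germs on the arc. By \eqref{eq:x}, so do the functions $e^{x_j}$.

Let $r\ge1$ be the dimension of the $\mathbb Q$-span of the germs $x_j-x_j(0)$. Then $x$ moves in an $r$-dimensional affine subspace $L\subset\C^4$ defined over $\R$. The function $1-|x|^2$ does not vanish identically on $L$. Letting $\lambda\to\infty$, we see that the second equation of \eqref{eq:secular} is a nontrivial algebraic relation on $L\times\C$. Hence $\mathbb K$ has transcendence degree at most $r$. This contradicts Theorem~\ref{thm:ax}, applied to a basis chosen among the $x_j-x_j(0)$.

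So every real solution is isolated, and by compactness there are finitely many for each $\ell$. By conservation of number, their total multiplicity is an upper semicontinuous function of $\ell$. It equals $2$ for large $|\ell|$ by Remark~\ref{rem:large}, and therefore it is bounded.
\end{proof}

\end{document}
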